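\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{openquestion}[theorem]{Open Question}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\Dec}{Dec}

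\begin{document}

\title{Krylov Methods are not Time-Optimal for\\ Dense Low-Rank Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A $(1+\eps)$-approximate rank-$1$ approximation in the spectral norm takes
$\Theta(\log(n)/\sqrt{\eps})$ matrix-vector products. The lower bound has been
read as evidence that the time $n^2\log(n)/\sqrt{\eps}$ of Krylov iteration on
a dense matrix cannot be improved much. We show that it can. For every fixed
$\delta>0$, a $(1+\eps)$-approximate rank-$k$ approximation of an $n\times d$
matrix, in the spectral norm and in all other Schatten norms, can be computed on
a word RAM in time
\[
   O\bigl(nd\,\tau^{\delta}\bigr)+(n+d)\,2^{O(\log^3\tau)},
   \qquad \tau=k\log(nd)/\eps .
\]
For dense matrices, this answers Woodruff's question on input-sparsity time
spectral low-rank approximation, up to the factor $\tau^\delta$ and with a
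quasi-polynomial in place of a polynomial in the additive term. The same bound,
with $\tau=\kappa\log(n/\eps)$, holds for solving a linear system of condition
number $\kappa$. In large dimension, the exponent $1/2$ in the running times of
Lanczos and conjugate gradients can therefore be replaced by any positive
constant.

Both results come from one simulation theorem: any $T$ adaptively chosen
products with $B$-bit vectors can be computed exactly and deterministically in
the time above, with $\tau=2TB$. The proof is elementary. It uses the
Walsh--Hadamard transform and Reed--Solomon codes, and no fast matrix
multiplication.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Introduction}

Large eigenvalue problems and linear systems are usually solved by multiplying
the input matrix by one vector after another. The running time of such a method
is the number of products times the cost of a product. Much work has gone into
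the first factor. In the \emph{matrix-vector product model}, where products are
the only access to the matrix, Krylov subspace methods are now known to be
optimal or nearly so for eigenvalue estimation~\cite{SAR18,BHSW20}, for linear
systems~\cite{BHSW20,DEM26} and for low-rank
approximation~\cite{BCW22,BN23,ZWZ26}. The second factor is normally taken to be
the size of the matrix.

Our main example is low-rank approximation (LRA). Given an $n\times d$ matrix
$A$, a rank $k$ and an accuracy $0<\eps<1$, the task is to find an orthogonal
projector $\Pi$ of rank at most $k$ with
\begin{equation}\label{eq:lra}
   \norm{A(I-\Pi)}_{\calS_p}\le(1+\eps)\min_{\operatorname{rank}(X)\le k}
   \norm{A-X}_{\calS_p}.
\end{equation}
The Schatten norm $\norm{\cdot}_{\calS_p}$ is the Frobenius norm for $p=2$ and
the spectral norm for $p=\infty$. In the Frobenius norm, sketching solves the
problem in time $O(\nnz(A))+(n+d)\poly(k/\eps)$~\cite{CW13}, so that $k$ and
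$\eps$ do not multiply the size of the input. Open Question~1 of Woodruff's
monograph~\cite{Woo14} asks for the same in the spectral norm. There, block
Krylov iteration takes $O(k\log(d)/\sqrt{\eps})$ products~\cite{MM15}. Bakshi and
Narayanan~\cite{BN23} proved that this number is optimal for $k=1$, and offered
their lower bound as an explanation of why Woodruff's question had seen no
progress.

For dense matrices, fast rectangular matrix multiplication~\cite{Cop82}
essentially removes the factor $k$ when $k$ is a small power of the dimension,
because the $k$ vectors of one iteration are available together. It does not
help with the factor $1/\sqrt{\eps}$, which counts iterations that each depend
on the previous one. This leaves the following question.

\begin{center}
\emph{Must $T$ adaptive matrix-vector products, and hence Spectral LRA and
linear systems,\\ cost about as much as one pass over the matrix per iteration?}
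\end{center}

\subsection{Our Results}

We show that for dense matrices the answer is no: in large dimension, $T$
products cost as much as $T^\delta$ passes, for any $\delta>0$.
Table~\ref{tab:comparison} compares the resulting bounds with earlier ones.

We work on a word RAM with $\Theta(\log(nd))$-bit words. Input matrices and
vectors have integer entries of absolute value $(nd)^{O(1)}$, and $n,d\ge2$.
Throughout, $\delta>0$ is an arbitrary fixed constant, and $O(\cdot)$ hides
constants that depend on it.

\begin{table}[hbt]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
Method & Rank-$1$ Spectral LRA & Positive definite system\\ \hline
Power or Richardson iteration & $O(n^2\log(n)/\eps)$ & $O(n^2\kappa\log(1/\eps))$\\ \hline
Krylov methods~\cite{MM15,HS52} & $O(n^2\log(n)/\sqrt{\eps})$ & $O(n^2\sqrt{\kappa}\log(1/\eps))$\\ \hline
Fast matrix multiplication~\cite{DDH07} & $n^{\omega+o(1)}$ & $n^{\omega+o(1)}$\\ \hline
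Theorems~\ref{thm:lra} and~\ref{thm:systems} & $O\bigl(n^2(\log(n)/\eps)^{\delta}\bigr)$ & $O\bigl(n^2(\kappa\log(n/\eps))^{\delta}\bigr)$\\ \hline
\end{tabular}
\caption{Running times on a dense $n\times n$ matrix when $1/\eps$ and $\kappa$
are at most $2^{c(\log n)^{1/3}}$, for a small constant $c=c(\delta)>0$. The
first three rows count arithmetic operations. Table lookup~\cite{Wil07} can save
a factor of up to $\log^2 n$ per product in the first two.}
\label{tab:comparison}
\end{table}

\begin{theorem}[Low-Rank Approximation]\label{thm:lra}
Given $A\in\Z^{n\times d}$, $1\le k\le\min(n,d)$ and $0<\eps<1$, let
$\tau=k\log(nd)/\eps$. There is a randomized algorithm that runs in time
\[
   O\bigl(nd\,\tau^\delta\bigr)+(n+d)\,2^{O(\log^3\tau)}
\]
and outputs a matrix $Y\in\Z^{d\times k}$ together with $AY$. With probability at
least $99/100$, the orthogonal projector $\Pi$ onto the column span of $Y$
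satisfies
\[
   \sigma_i\bigl(A(I-\Pi)\bigr)\le(1+\eps)\,\sigma_{k+i}(A)
   \qquad\text{for all } i\ge1 .
\]
In particular, \eqref{eq:lra} holds for all $1\le p\le\infty$ at once.
\end{theorem}

\begin{remark}[On Woodruff's Question]
If $\nnz(A)=\Omega(nd)$, the leading term is $O(\nnz(A)\,\tau^\delta)$, while that
of block Krylov iteration is $O(\nnz(A)\,k\log(d)/\sqrt{\eps})$. This falls short
of the bound asked for in~\cite{Woo14} in three ways: the matrix must be dense,
the factor $\tau^\delta$ remains, and the additive term is quasi-polynomial in
$\tau$.
\end{remark}

\begin{remark}[Range of Parameters]
The first term dominates whenever $\tau\le2^{c(\log\min(n,d))^{1/3}}$, where
$c=c(\delta)>0$. For square matrices this range contains every polylogarithmic
$k/\eps$. In this range the improvement is polynomial in $1/\eps$. As a function
of $n$ it can exceed every power of $\log n$, but it is always $n^{o(1)}$. The
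constant in the exponent of the additive term is doubly exponential in
$1/\delta$, so the algorithm is not practical.
\end{remark}

The same improvement applies to the dependence of linear solvers on the
condition number.

\begin{theorem}[Linear Systems]\label{thm:systems}
Given an invertible $A\in\Z^{n\times n}$, a bound
$\kappa\ge\norm{A}\,\norm{A^{-1}}$, a vector $b\in\Z^n$ and $0<\eps\le1/2$, let
$\tau=\kappa\log(n/\eps)$. There is a deterministic algorithm that outputs a
rational vector $x$ with $\norm{Ax-b}_2\le\eps\norm{b}_2$ in time
$O(n^2\tau^\delta)+n\,2^{O(\log^3\tau)}$.
\end{theorem}

Neither theorem needs a new iteration. Both follow by running a textbook method
through the next result, which applies to every matrix-vector algorithm whose
query vectors have bounded precision.

\begin{theorem}[Simulating Adaptive Products]\label{thm:simulation}
Given $A\in\Z^{n\times d}$ and integers $T,B\ge1$, a deterministic algorithm can
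answer any online sequence of $T$ queries $v\mapsto Av$ or $v\mapsto A^\top v$,
where each $v$ has integer entries of absolute value less than $2^B$, in total
time
\[
   O\bigl(nd\,(TB)^\delta\bigr)+(n+d)\,2^{O(\log^3(2TB))}.
\]
The answers are exact, and the bound includes all preprocessing.
\end{theorem}

\begin{remark}[Products vs.\ Time]
There is no conflict with the lower bounds of~\cite{BN23,ZWZ26,DEM26}. Our
algorithms compute even more products than Krylov methods do, but each product
reads far fewer than $nd$ numbers. The hard distribution of~\cite{BN23} is dense
and is insensitive to rounding its entries to $O(\log n)$ bits, so
Theorem~\ref{thm:lra} applies to it.
\end{remark}

Theorem~\ref{thm:simulation} in turn rests on a data structure.

\begin{theorem}[Products after Almost Linear Preprocessing]\label{thm:ds}
Given $A\in\Z^{n\times d}$ and $g\ge2$, one can deterministically build, in time
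$O(nd\,g^\delta)$, a data structure that computes $Av$ for any $v\in\{0,1\}^d$ in
worst-case time
\[
   O(nd/g)+(n+d)\,2^{O(\log^3 g)}.
\]
\end{theorem}

What matters for our applications is that a speedup of $g$ costs only $g^\delta$
passes of preprocessing. An iterative method asks few queries, so it cannot
amortize an expensive preprocessing step. With table lookup, the same speedup
costs $2^{\Theta(g)}$ passes, leaving aside word-level parallelism.

\begin{remark}[Long Iterations]
Take $d=n$ and $g=2^{c(\log n)^{1/3}}$ for a small $c$. After $n^{2+o(1)}$
preprocessing, each product with a vector of $\poly(\log n)$-bit entries takes
time $n^2/2^{\Omega((\log n)^{1/3})}$. So products in methods that run for too
many iterations to be covered by Table~\ref{tab:comparison} still gain a factor
$2^{\Omega((\log n)^{1/3})}$.
\end{remark}

\subsection{Open Problems}

\begin{openquestion}[Polynomial Additive Term]
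Can $2^{O(\log^3\tau)}$ be replaced by $\poly(\tau)$ in Theorem~\ref{thm:lra}? This
would extend the improvement to polynomially small $\eps$.
\end{openquestion}

\begin{openquestion}[Sparse Matrices]
Can $nd$ be replaced by $\nnz(A)$? Our construction needs many rows that share
the same set of columns, and a sparse matrix need not have any.
\end{openquestion}

\section{Technical Overview}\label{sec:overview}

We first give a complete small version of the construction. We then explain why
it should be iterated, and what has to change for that to work.

\subsection{A Warm-up: Two Reads per Row}\label{sec:warmup}

Let $X$ be a matrix with $b\ge3$ columns and many rows. A query is a string
$q\in H=\F_2^b$, and we want $\sum_j(-1)^{q_j}X_{p,j}$ for every row $p$. Storing
$X$ itself costs $b$ reads per row. Storing all answers costs one read per row,
but takes $Q=2^b$ cells per row. We will get two reads per row from $O(b)$ cells
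per row, by superimposing the answer tables of different rows.

Let $D=\lfloor Q/(2b+2)\rfloor$. Call a string $\xi\in H^D$ a \emph{label} if
exactly one of its $D$ symbols is $0$ and none is a unit vector $e_j$. The number
of labels is
\[
   P=D(Q-b-1)^{D-1}\ge\tfrac12DQ^{D-1}.
\]
Suppose that $X$ has $P$ rows, indexed by the labels. Let $\xi^{(j)}$ be $\xi$
with its zero replaced by $e_j$. We use $X_{\xi,j}$ as a Fourier coefficient at
the frequency $\xi^{(j)}$, and store the array
\[
   y(z)=\sum_{\xi,j}X_{\xi,j}\,(-1)^{\ip{\xi^{(j)},z}},\qquad z\in H^D .
\]
It has $Q^D=O(bP)$ cells. Given $q$, let $h(z)$ be the number of positions
$u\in[D]$ with $z_u=q$. At most $DQ^{D-1}\le2P$ cells have $h(z)\ne0$. We claim
that these cells suffice: for every label $\xi'$,
\begin{equation}\label{eq:warmup}
   \sum_z h(z)\,y(z)\,(-1)^{\ip{\xi',z}}=Q^{D-1}\sum_j(-1)^{q_j}X_{\xi',j}.
\end{equation}
Indeed, the sum of $(-1)^{\ip{\xi^{(j)}+\xi',z}}$ over the slice $z_u=q$ vanishes
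unless $\xi^{(j)}$ and $\xi'$ agree outside position $u$. The string $\xi^{(j)}$
contains a unit vector and no zero. The only way to make it a label by changing
one symbol is to turn $e_j$ back into $0$. So $\xi'=\xi$, the position $u$ is that
of the zero, and the sum is $Q^{D-1}(-1)^{q_j}$.

\subsection{Turning the Identity into a Recursion}

The warm-up needs a number of rows that is doubly exponential in $b$, so it saves
very little by itself. Its value lies in the shape of~\eqref{eq:warmup}, which
reads
\[
   \Dec\bigl(h\odot\Enc(X)\bigr)=\text{const}\cdot Xv .
\]
Here $\odot$ is the entrywise product, and the linear maps $\Enc$ and $\Dec$ do
not depend on the query. Cut a large matrix into blocks and encode each one. As
$\Dec$ is the same for all blocks, we may add up the blocks of a block row before
decoding. For a fixed cell $z$, this sum is again a matrix-vector product. Its
matrix consists of the $z$-th cells of all blocks, and its vector consists of the
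values $h(z)$ for the different column windows.

One product has thus become many smaller products. Their matrices are larger in
total by an absolute constant factor. Their vectors are sparse, and the work
needed to evaluate them directly has dropped by a factor that we can make any
large constant. If this step can be repeated $\Theta(\log g)$ times, the work
drops by $g$ while the total size grows by only $g^\delta$.

\subsection{Handling Sparse Queries}

The warm-up cannot be repeated. Once the query is sparse, a window of $b$ columns
rarely contains two nonzero entries, and there is nothing to merge. We need to
merge $m$ nonzero entries that are scattered over a window of $m2^K$ columns,
where $K=\Theta(\log g)$. Think of the window as $m$ tables of length $2^K$, from
each of which the query selects one entry. Such a query has $mK$ bits, and
treating it as one symbol would take $\exp(g^{\Omega(1)})$ rows.

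We instead write the query as $K$ symbols over a constant-size alphabet. A
position becomes a \emph{curve}, which passes through one point in each line of a
$K\times D$ grid. With $D=O(K)$ there are exponentially many curves, and the array
has only $2^{O(K^2)}$ cells. The difficulty is that curves intersect, which
creates new interference between rows. We can afford only an absolute constant
factor of loss in removing it, independent of both $m$ and $K$.

Reed--Solomon codewords have the two properties we need. Any two of them share
only a small fraction of their points, and a typical pair shares $O(1)$ points.
This lets us remove all interference by discarding half of the labels
(Lemmas~\ref{lem:isolation} and~\ref{lem:count}). The result is two reads per row
in place of $m$, with $32$ times the storage (Theorem~\ref{thm:select}). A
recursion of depth $O(\log g)$ then needs $2^{O(\log^3g)}$ rows and columns, which
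is the source of the additive term.

\subsection{From Products to Linear Algebra}

Theorem~\ref{thm:simulation} charges only an arbitrarily small power of $TB$ in
its leading term. Polynomial losses in the number of iterations or in the
precision therefore do not matter. We run plain subspace iteration and plain
Richardson iteration in exact integer arithmetic, and need neither acceleration
nor an analysis of rounding errors.

Bounded precision of the query is essential. Suppose that a structure stores
finitely many linear forms in $A$ and answers all real queries. The queries that
can be answered from a given set of cells form a subspace, and $\R^d$ is not a
finite union of proper subspaces. So some set of cells that is actually read
answers every query, and it must have at least $nd$ elements.

\section{Additional Related Work}

\paragraph{Faster iterative methods.}
Sampling improves on Krylov methods when the spectrum decays, for instance when
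the stable rank is small~\cite{GHJ16}. Kacham and Woodruff~\cite{KW24} use
rectangular matrix multiplication to speed up Schatten-$p$ LRA by trading
iterations for block size. Our results assume nothing about the spectrum and
include $p=\infty$, where a moderately larger block size does not reduce the
number of iterations~\cite{BN23}.

\paragraph{Products with a preprocessed matrix.}
The Four Russians method~\cite{ADKF70} saves a logarithmic factor, and
Williams~\cite{Wil07} obtains time $O(n^2/\log^2n)$ per product over a finite
semiring after $n^{2+\delta}$ preprocessing. The online matrix-vector problem
of~\cite{HKNS15} is the Boolean case. For that case Larsen and
Williams~\cite{LW17} save a factor $2^{\Omega(\sqrt{\log n})}$ in amortized time,
but their method decides whether a sum is nonzero and does not compute it. Larger
savings are known for structured matrices~\cite{ABM25}. Strong cell-probe lower
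bounds hold over very large fields~\cite{CGL15}, and for structures that store
little beyond the matrix itself~\cite{CKL18}. Neither setting is ours.

The closest result in spirit is that of Alman and Vassilevska
Williams~\cite{AV26}, who show that a bilinear identity can be organized so that
a query touches few of its terms. They obtain polynomial savings for \emph{hinted}
products, in which the query comes from a polynomially long list known in
advance. An iterative method has no such list.

\paragraph{Sources of the construction.}
The idea behind the warm-up comes from coded caching, introduced by Maddah-Ali
and Niesen~\cite{MN14}, and in particular from its product-form
schemes~\cite{YCTC17}. There, one stored sum is useful to many users at once;
here the users are all possible queries. A related cancellation appears in the
protocols of Pudl\'ak, R\"odl and Sgall~\cite{PRS97}. Packing several products
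into one Fourier transform, by choosing supports that do not interfere, follows
the group-theoretic approach to matrix multiplication~\cite{CKSU05}. Our family
of curves is the polynomial design of Nisan and Wigderson~\cite{NW94}. The
analysis of subspace iteration in Section~\ref{sec:applications} adapts a standard
one~\cite{HMT11} to an integer starting block.

\section{Preliminaries}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. We write $\norm{A}$ for the
spectral norm and $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ for the singular values,
extended by zeros. The Schatten-$p$ norm is the $\ell_p$ norm of this sequence. By
the Eckart--Young--Mirsky theorem, the minimum in~\eqref{eq:lra} is the $\ell_p$
norm of $(\sigma_{k+i}(A))_{i\ge1}$. The indicator vector of a set $S$ is
$\mathbf 1_S$.

\paragraph{The Walsh--Hadamard Transform.}
Let $\Gamma=\F_2^U$ for a finite set $U$, and let $\chi_\xi(z)=(-1)^{\ip{\xi,z}}$.
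The transform of $f:\Gamma\to\Z$ is $\hat f(\xi)=\sum_zf(z)\chi_\xi(z)$. It
satisfies $\sum_\xi\hat f(\xi)\chi_\xi(z)=|\Gamma|f(z)$. It can be computed with
$O(|\Gamma|\log|\Gamma|)$ additions and subtractions, and every intermediate
value is at most $\norm{f}_1$ in absolute value.

\begin{fact}[Character Sums over a Slice]\label{fact:slice}
Let $I\subseteq U$, $q\in\F_2^I$ and $\eta\in\Gamma$. Then
\[
  \sum_{z:\;z|_I=q}\chi_\eta(z)=
  \begin{cases}
    2^{|U|-|I|}\,(-1)^{\ip{\eta|_I,\,q}} & \text{if $\eta$ vanishes outside $I$,}\\
    0 & \text{otherwise.}
  \end{cases}
\]
\end{fact}

\paragraph{Binary Weight.}
For an integer $x\ge0$, let $\wt(x)$ be the number of ones in its binary
expansion. For a vector $v$ of nonnegative integers, let
$\wt(v)=\sum_j\wt(v_j)$.

\begin{fact}[Properties of the Weight]\label{fact:weight}
For integers $x,y,j\ge0$ we have $\wt(x+y)\le\wt(x)+\wt(y)$ and
$\wt(2^jx)=\wt(x)\le x$. A vector $v$ has at most $\wt(v)$ nonzero entries.
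\end{fact}

\section{Summing Table Entries with Two Reads per Row}\label{sec:select}

This section proves the identity on which everything else rests. Each row holds
$m$ tables. A query selects one entry and one sign per table, the same in every
row, and asks for the signed sum in each row.

\begin{theorem}[Selection Identity]\label{thm:select}
Let $m\ge8$ be a power of two, let $K\ge1$ be an integer, and let $W=m2^K$. There
are powers of two $P_0,N_0,Z_0$ with
\[
   N_0=32\,WP_0,\qquad 2Z_0\le N_0\le2^{C_mK^2},
\]
where $C_m$ depends only on $m$, and integer linear maps $\Enc_0$ and $\Dec_0$ with
the following properties. The map $\Enc_0$ sends a family $x$ of tables
$x_{p,t}:\F_2^K\to\Z$, for $p\in[P_0]$ and $t\in[m]$, to $\Z^{N_0}$. The map
$\Dec_0$ sends $\Z^{N_0}$ to $\Z^{P_0}$.
\begin{enumerate}
\item For all $i_1,\dots,i_m\in\F_2^K$ and $\gamma\in\F_2^m$ there is
$h\in\Z_{\ge0}^{N_0}$ with $\norm{h}_1=2P_0$ such that, for all $x$ and $p$,
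\[
   \Dec_0\bigl(h\odot\Enc_0(x)\bigr)_p
   =Z_0\sum_{t=1}^m(-1)^{\gamma_t}x_{p,t}(i_t).
\]
\item The two maps, and any one vector $h$, can be constructed deterministically
in time $N_0^{O(1)}$. Each map can then be applied with $O(N_0\log N_0)$
operations, on numbers at most $N_0^2$ times the largest input in absolute value.
\end{enumerate}
\end{theorem}

We fix the following parameters. The alphabet is $H=\F_2^{[m]\times\{0,1\}}$, of
size $Q=4^m$. Let $D$ be the least power of two with $D\ge2^{8m(m+1)}K$, and let
\[
   M=\frac{Q^K}{16W},\qquad a=\left\lfloor\frac{\log M}{\log D}\right\rfloor .
\]
Then $M\ge1$ is a power of two. Since $\log M\le2mK$, we have
\begin{equation}\label{eq:params}
   D\ge QK,\qquad a\le\frac{K}{4(m+1)}<K .
\end{equation}
For $r,u\in[D]^K$, let $\agr(r,u)$ be the number of $s\in[K]$ with $r_s=u_s$.

\begin{lemma}[Curves with Small Intersections]\label{lem:curves}
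There is an explicit set $\calC\subseteq[D]^K$ of size $M$ such that
$\agr(r,u)\le a$ for all distinct $r,u\in\calC$, and
\[
   \sum_{u\in\calC\setminus\{r\}}Q^{\agr(r,u)}\le3M
   \qquad\text{for every }r\in\calC .
\]
\end{lemma}

\begin{proof}
Identify $[D]$ with the field $\F_D$, and $[K]$ with $K$ distinct elements of it.
The number $M/D^a$ is an integer in $[1,D)$; fix a set $\Lambda\subseteq\F_D$ of
that size. Let $\calC$ consist of the evaluation vectors of the polynomials
$c_0+c_1X+\dots+c_aX^a$ over $\F_D$ with $c_a\in\Lambda$. Two distinct such
polynomials agree in at most $a<K$ points. This gives $|\calC|=M$ and the first
claim.

Fix $r\in\calC$ and $I\subseteq[K]$. If $|I|>a$, no $u\ne r$ agrees with $r$ on
$I$. If $|I|\le a$, then for each $c_a$ exactly $D^{a-|I|}$ choices of
$c_0,\dots,c_{a-1}$ give agreement on $I$. In both cases at most $MD^{-|I|}$
elements $u\ne r$ agree with $r$ on $I$. Now $Q^{\agr(r,u)}$ is the sum of
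$(Q-1)^{|I|}$ over all sets $I$ on which $r$ and $u$ agree. Hence, by
\eqref{eq:params},
\[
   \sum_{u\ne r}Q^{\agr(r,u)}\le\sum_{I\subseteq[K]}(Q-1)^{|I|}MD^{-|I|}
   \le M(1+Q/D)^K\le3M .\qedhere
\]
\end{proof}

We call the elements of $\calC$ \emph{curves}, and view a curve $r$ as the set of
points $(s,r_s)$ in the grid $[K]\times[D]$. Let $\Gamma=H^{[K]\times[D]}$ be the
group of all ways to write a symbol at each grid point. For $\xi\in\Gamma$, let
$\xi|_r=(\xi_{s,r_s})_{s\in[K]}\in H^K$ be the string read along $r$. For
$\pi\in H^K$, let $\iota_r(\pi)\in\Gamma$ be equal to $\pi$ along $r$ and zero
elsewhere.

\begin{definition}[Patterns and Light Strings]
For $t\in[m]$ and $\alpha\in\F_2^K$, the \emph{pattern} $\pi_{t,\alpha}\in H^K$ is
the string whose $s$-th symbol is the unit vector of $H$ at coordinate
$(t,\alpha_s)$. A string in $H^K$ is \emph{light} if at most $a$ of its symbols are
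nonzero. A string is \emph{forbidden} if it is a pattern or is light.
\end{definition}

There are $W$ patterns. None is light, because all $K>a$ of its symbols are
nonzero. By~\eqref{eq:params}, the number of light strings is at most
\[
   \sum_{j\le a}\binom KjQ^j\le(4Q)^a\sum_{j=0}^K\binom Kj4^{-j}
   \le2^{K/2}(5/4)^K\le2^K .
\]
So there are at most $2W$ forbidden strings.

\begin{definition}[Good Labels]\label{def:good}
A \emph{label} is a pair $(\xi,r)\in\Gamma\times\calC$ with $\xi|_r=0$. It is
\emph{bad} if there are a curve $u\ne r$ and a forbidden string $f$ such that
$\xi|_u$ agrees with $f$ at every $s$ with $u_s\ne r_s$. Otherwise it is
\emph{good}.
\end{definition}

The next lemma says that good labels do not interfere with one another.

\begin{lemma}[Isolation]\label{lem:isolation}
Let $(\xi,r)$ and $(\xi',r')$ be good labels, let $\pi$ be a pattern, and let
$u\in\calC$. If $\xi+\iota_r(\pi)$ and $\xi'$ agree at all grid points outside
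$u$, then $r=r'=u$ and $\xi=\xi'$.
\end{lemma}

\begin{proof}
Let $\zeta=\xi+\iota_r(\pi)$. It equals $\pi$ along $r$ and equals $\xi$ elsewhere.

Suppose first that $r'\ne u$. These two curves share at most $a$ points, and
$\xi'|_{r'}=0$, so $\zeta|_{r'}$ is light. As $\zeta|_r=\pi$ is not light, we have
$r'\ne r$. But $\xi|_{r'}$ agrees with the light string $\zeta|_{r'}$ at every $s$
with $r'_s\ne r_s$. This makes $(\xi,r)$ bad, a contradiction. Hence $r'=u$.

Suppose next that $r\ne r'$. Since $\xi'$ and $\zeta$ agree outside $r'$, the string
$\xi'|_r$ agrees with the pattern $\pi$ at every $s$ with $r_s\ne r'_s$. This makes
$(\xi',r')$ bad, a contradiction. Hence $r=r'=u$.

Finally, $\xi$ and $\xi'$ both equal $\zeta$ outside $r$ and both vanish on $r$, so
they are equal.
\end{proof}

\begin{lemma}[Half of the Labels are Good]\label{lem:count}
There are at least $|\Gamma|/(32W)$ good labels.
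\end{lemma}

\begin{proof}
Fix $r\in\calC$ and choose $\xi$ uniformly subject to $\xi|_r=0$. For $u\ne r$, the
symbols of $\xi|_u$ at the $K-\agr(r,u)$ indices with $u_s\ne r_s$ are independent
and uniform in $H$. By a union bound and Lemma~\ref{lem:curves},
\[
   \Pr[(\xi,r)\text{ is bad}]\le2W\sum_{u\ne r}Q^{\agr(r,u)-K}
   \le\frac{6WM}{Q^K}=\frac38 .
\]
The total number of labels is $M|\Gamma|/Q^K=|\Gamma|/(16W)$, and at least half of
them are good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Set $N_0=|\Gamma|$, $P_0=|\Gamma|/(32W)$ and $Z_0=2^K|\Gamma|/Q^K$. These are
integer powers of two, $2Z_0\le N_0$, and
$\log N_0=2mKD\le4m\,2^{8m(m+1)}K^2$. By Lemma~\ref{lem:count} we can assign
distinct good labels $(\xi_p,r_p)$ to the rows $p\in[P_0]$. For $z\in\Gamma$ and
$y\in\Z^\Gamma$, define
\[
  \Enc_0(x)(z)=\sum_{p,t,\alpha}\hat x_{p,t}(\alpha)\,
      \chi_{\xi_p+\iota_{r_p}(\pi_{t,\alpha})}(z),
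  \qquad
  \Dec_0(y)_p=\sum_{z\in\Gamma}y(z)\,\chi_{\xi_p}(z),
\]
where $\hat x_{p,t}$ is the Walsh--Hadamard transform of $x_{p,t}$ on $\F_2^K$.

Given $i_1,\dots,i_m$ and $\gamma$, define $q\in H^K$ by
\[
   q_s(t,b)=b\cdot(i_t)_s+\mathbf 1[s=1]\cdot\gamma_t
   \qquad(s\in[K],\ t\in[m],\ b\in\{0,1\}).
\]
Then $\ip{\pi_{t,\alpha},q}=\sum_sq_s(t,\alpha_s)=\ip{\alpha,i_t}+\gamma_t$ in
$\F_2$. Let
\[
   h(z)=\bigl|\{u\in\calC:\ z|_u=q\}\bigr| .
\]
Each curve contributes to $|\Gamma|/Q^K$ cells, so
$\norm{h}_1=M|\Gamma|/Q^K=2P_0$. For a row $p'$,
\[
  \Dec_0\bigl(h\odot\Enc_0(x)\bigr)_{p'}
  =\sum_{p,t,\alpha}\hat x_{p,t}(\alpha)\sum_{u\in\calC}\ \sum_{z:\;z|_u=q}
      \chi_{\xi_p+\iota_{r_p}(\pi_{t,\alpha})+\xi_{p'}}(z).
\]
By Fact~\ref{fact:slice}, the innermost sum is zero unless
$\xi_p+\iota_{r_p}(\pi_{t,\alpha})$ and $\xi_{p'}$ agree outside $u$. By
Lemma~\ref{lem:isolation}, this forces $p=p'$ and $u=r_p$. In that case the
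frequency is $\iota_u(\pi_{t,\alpha})$ and the sum equals
$(|\Gamma|/Q^K)(-1)^{\ip{\pi_{t,\alpha},q}}$. The whole expression is therefore
\[
  \frac{|\Gamma|}{Q^K}\sum_t(-1)^{\gamma_t}\sum_\alpha
      \hat x_{p',t}(\alpha)(-1)^{\ip{\alpha,i_t}}
  =Z_0\sum_t(-1)^{\gamma_t}x_{p',t}(i_t).
\]
This proves the first property.

For the second, there are at most $N_0$ labels, curves and forbidden strings, so
the good labels and the vector $h$ can be found by exhaustive search. To apply
$\Enc_0$, transform each table, add the $WP_0$ coefficients into an array indexed
by $\Gamma$, and transform that array. To apply $\Dec_0$, transform once and read
off $P_0$ entries. Values grow by a factor of at most $2^KWP_0\le N_0^2$ in the
first case and $N_0$ in the second.
\end{proof}

\section{A Data Structure for Matrix-Vector Products}\label{sec:ds}

We now prove Theorems~\ref{thm:ds} and~\ref{thm:simulation}. We first extend the
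selection identity to an arbitrary set of columns, and then apply it recursively.

\subsection{Arbitrary Sets of Columns}

A set of columns might fall entirely into one table. To deal with this
deterministically, we let different groups of rows distribute the columns among
the tables in different ways.

\begin{lemma}[Window Identity]\label{lem:window}
Let $m=2^\mu\ge8$, $K\ge1$ and $W=m2^K$. There are powers of two $P,N,Z$ with
$N=32WP$ and $Z\le N\le2^{C'_mK^2}$, integer linear maps
$\Enc:\Z^{P\times W}\to\Z^N$ and $\Dec:\Z^N\to\Z^P$, and for each
$S\subseteq[W]$ a vector $h_S\in\Z_{\ge0}^N$, such that for all
$X\in\Z^{P\times W}$,
\begin{equation}\label{eq:window}
   \Dec\bigl(h_S\odot\Enc(X)\bigr)=Z\cdot X\mathbf 1_S
   \qquad\text{and}\qquad
   \norm{h_S}_1\le P\Bigl(\frac{8|S|}{m}+m\Bigr).
\end{equation}
The second property of Theorem~\ref{thm:select} holds with $N$ in place of $N_0$.
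\end{lemma}

\begin{proof}
Identify $[m]$ with $\F_2^\mu$ and $[W]$ with $\F_2^\mu\times\F_2^K$. Take one copy
of Theorem~\ref{thm:select}, with its own $P_0$ rows and $N_0$ cells, for each of
the $m^K$ linear maps $\phi:\F_2^K\to\F_2^\mu$. In copy $\phi$, column $(t,i)$ is
stored in table $t+\phi(i)$ at index $i$; this is a bijection. Let $P=m^KP_0$,
$N=m^KN_0$ and $Z=2Z_0$, and let $\Enc$ and $\Dec$ act on each copy separately.

Fix $S$ and a copy $\phi$. Let $\lambda_t$ be the number of columns of $S$ in table
$t$, and let $\lambda(\phi)=\max_t\lambda_t$. Split $S$ into $\lambda(\phi)$ parts,
each having at most one column in every table. For one part, let $i_t$ be the
index of its column in table $t$, and let $i_t=0$ if it has none there. Apply
Theorem~\ref{thm:select} twice with these indices: once with all signs positive,
and once with negative signs exactly on the tables that the part misses. The sum
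of the two vectors $h$ has $\ell_1$ norm $4P_0$. The missed tables cancel, so this
sum decodes to $2Z_0$ times the sum of the columns in the part. Let $h_S$, on copy
$\phi$, be the sum of these vectors over all parts. This gives the identity
in~\eqref{eq:window}, with $\norm{h_S}_1=4P\cdot\E_\phi\,\lambda(\phi)$.

For a uniformly random $\phi$, two distinct columns $(t,i)$ and $(t',i')$ share a
table with probability $0$ if $i=i'$, and $1/m$ otherwise. Thus
$\E\sum_t\lambda_t^2\le|S|+|S|^2/m$. Since $\sum_t\lambda_t=|S|$, this gives
$\E\sum_t(\lambda_t-|S|/m)^2\le|S|$. Therefore
\[
   \E_\phi\,\lambda(\phi)\le\frac{|S|}m+\sqrt{|S|}\le\frac{2|S|}m+\frac m4 ,
\]
which is the bound in~\eqref{eq:window}. The bounds on time and on the size of the
numbers carry over copy by copy.
\end{proof}

\subsection{The Recursion}

Given $\delta$ and $g$, set
\begin{equation}\label{eq:choice}
   \mu=3+\lceil6/\delta\rceil,\qquad m=2^\mu,\qquad
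   L=\Bigl\lceil\frac{\log g}{\mu-3}\Bigr\rceil,\qquad K=(\mu+3)L,
\end{equation}
and take $W,P,N,Z$ from Lemma~\ref{lem:window}. The number $m$ is a constant, so
$\log N=O(L^2)$ and $N^L=2^{O(\log^3g)}$. The data structure is a complete $N$-ary
tree of depth $L$, with a matrix at each node.

\begin{mdframed}
\begin{algorithm}[Preprocessed Matrix-Vector Product]\label{alg:ds}\mbox{}
\begin{description}
\item[Input:] $A\in\Z^{n\times d}$, where $P^L$ divides $n$ and $W^L$ divides $d$.
\item[Preprocessing:] The root holds $A$. A node of depth less than $L$ cuts its
matrix $X$ into $P\times W$ blocks $X_{b,w}$. For $c\in[N]$, its $c$-th child holds
the matrix $X^{(c)}$ with entries $X^{(c)}(b,w)=\Enc(X_{b,w})(c)$.
\item[Query:] To compute $Xv$ at a node, for a vector $v$ of nonnegative integers:
\begin{enumerate}
\item At a leaf, add up the columns $j$ of $X$ with $v_j\ne0$, each multiplied by
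$v_j$, and return the result.
\item Otherwise, let $S_{w,j}\subseteq[W]$ be the set of columns in window $w$ at
which bit $j$ of $v$ is one. For each $c\in[N]$, form the vector $v^{(c)}$ with
entries
\[
   v^{(c)}_w=\sum_{j\ge0}2^j\,h_{S_{w,j}}(c).
\]
(Empty sets contribute nothing, since $h_\emptyset=0$.)
\item Recursively compute $y^{(c)}=X^{(c)}v^{(c)}$ for each $c\in[N]$.
\item Return the vector whose $b$-th block is
$Z^{-1}\Dec\bigl((y^{(c)}_b)_{c\in[N]}\bigr)$.
\end{enumerate}
\end{description}
\end{algorithm}
\end{mdframed}

\begin{lemma}[Correctness]\label{lem:correct}
At every node, the query procedure returns $Xv$.
\end{lemma}

\begin{proof}
We use induction from the leaves. At an internal node,
\[
   (y^{(c)}_b)_{c\in[N]}=\sum_w\sum_j2^j\,h_{S_{w,j}}\odot\Enc(X_{b,w}).
\]
By linearity and~\eqref{eq:window}, $\Dec$ maps this vector to
$Z\sum_wX_{b,w}\sum_j2^j\mathbf 1_{S_{w,j}}$. That is $Z$ times the $b$-th block of
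$Xv$.
\end{proof}

The entries of the query vectors grow as we go down the tree, so we measure these
vectors by their binary weight.

\begin{lemma}[Decay of the Weight]\label{lem:decay}
Suppose that the root receives a vector in $\{0,1\}^d$. Then all vectors received
at depth $i$ have entries less than $2N^i$, and the vectors received by the leaves
have total weight $O(P^Ld/g)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:window}, every entry of every $h_S$ is at most $2PW\le N$. If the
entries of $v$ are less than a power of two $2^\beta$, those of $v^{(c)}$ are thus
less than $2^\beta N$. This proves the first claim. In particular, all entries have
at most $\beta=1+L\log N=O(L^3)$ bits.

Consider a node of depth $i<L$ that receives $v$. It has $d/W^{i+1}$ windows, and
$\sum_{w,j}|S_{w,j}|=\wt(v)$. By Fact~\ref{fact:weight} and~\eqref{eq:window},
\[
   \sum_{c\in[N]}\wt(v^{(c)})\le\sum_w\sum_{j<\beta}\norm{h_{S_{w,j}}}_1
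   \le P\Bigl(\frac8m\wt(v)+\frac{m\beta d}{W^{i+1}}\Bigr).
\]
Let $\Phi_i$ be $P^{-i}$ times the total weight of the vectors at depth $i$. Sum the
last inequality over the $N^i=(32WP)^i$ nodes of depth $i$, and use $W=m2^K$:
\[
   \Phi_{i+1}\le\frac8m\,\Phi_i+\frac{32^i\beta d}{2^K},\qquad\Phi_0\le d .
\]
As $8/m\le1$ and $\sum_{i<L}32^i\le32^L$, the choices in~\eqref{eq:choice} give
\[
   \Phi_L\le d\,2^{-(\mu-3)L}+\beta d\,2^{5L-K}
   =d\,2^{-(\mu-3)L}\bigl(1+\beta2^{-L}\bigr).
\]
Finally $2^{(\mu-3)L}\ge g$ and $\beta2^{-L}=O(1)$, so $\Phi_L=O(d/g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ds}]
Let $c_0\ge1$ be a constant such that the constructions in
Lemma~\ref{lem:window} take time $O(N^{c_0})$. If $\min(n,d)<N^{c_0L}$, then
$nd\le(n+d)2^{O(\log^3g)}$ and the direct product meets the bound. So assume that
$\min(n,d)\ge N^{c_0L}$. Pad $A$ with zeros so that $P^L$ divides $n$ and $W^L$
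divides $d$. This at most doubles each dimension. We use Algorithm~\ref{alg:ds},
which is correct by Lemma~\ref{lem:correct}.

\emph{Size of the numbers.} Matrix entries grow by a factor of at most $N^2$ per
level, and query entries are less than $2N^L$. Every number that arises is
therefore at most $dN^{O(L)}$ times the largest entry of $A$, or $1$, in absolute
value. This is $(nd)^{O(1)}$, so every arithmetic operation takes constant time.

\emph{Preprocessing.} Constructing $\Enc$ and $\Dec$ takes time $O(\min(n,d))$. The
matrices at depth $i$ have $N^i(n/P^i)(d/W^i)=32^ind$ entries in total. Encoding
costs $O(\log N)=O(L^2)$ per entry produced. The total time is thus
$O(L^232^Lnd)=O(64^Lnd)$, and $64^L\le64\,g^{6/(\mu-3)}\le64\,g^\delta$.

\emph{Query.} Each leaf has $n/P^L$ rows. By Lemma~\ref{lem:decay} and
Fact~\ref{fact:weight}, the leaves together add up $O(P^Ld/g)$ columns, which takes
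time $O(nd/g)$. The remaining work is to form and scan the query vectors, to
initialize the outputs, and to decode. It reads no matrix entries, and takes time
$(n+d)\beta N^{O(1)}$ per node. There are at most $2N^L$ nodes, so this work totals
$(n+d)N^{O(L)}=(n+d)2^{O(\log^3g)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
Apply Theorem~\ref{thm:ds} to $A$ and to $A^\top$ with $g=2TB$. Split each query
into its positive and negative parts, and split each part into $B$ binary vectors.
This gives $g$ binary queries in all, with total cost
$O(nd)+g(n+d)2^{O(\log^3g)}$. Recombining the answers takes
$O(TB^2(n+d))$ word operations. The preprocessing takes time $O(nd\,g^\delta)$.
\end{proof}

\section{Upper Bounds for LRA and Linear Systems}\label{sec:applications}

It remains to prove Theorems~\ref{thm:lra} and~\ref{thm:systems}. All arithmetic in
this section is exact.

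\subsection{Low-Rank Approximation}

\begin{mdframed}
\begin{algorithm}[Exact Subspace Iteration]\label{alg:lra}\mbox{}
\begin{description}
\item[Input:] $A\in\Z^{n\times d}$, a rank $k$ and an accuracy $\eps$.
\begin{enumerate}
\item Let $J$ be the power of two in $[100k,200k)$. Draw
$\Omega\in\Z^{d\times k}$ with independent entries that are uniform in $[J]$.
\item Let $\ell=\lceil\ln(401d^3)/\eps\rceil$. Compute $Y=(A^\top A)^\ell\,\Omega$
and $AY$ one product at a time, using Theorem~\ref{thm:simulation}.
\end{enumerate}
\item[Output:] $Y$ and $AY$.
\end{description}
\end{algorithm}
\end{mdframed}

The output determines the approximation in factored form, since
$A\Pi=(AY)(Y^\top Y)^{+}Y^\top$. Let $V\in\R^{d\times k}$ have as its columns
orthonormal right singular vectors for the $k$ largest singular values of $A$.

\begin{lemma}[The Starting Block]\label{lem:start}
With probability at least $99/100$, the matrix $G=V^\top\Omega$ is invertible and
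$\norm{I-\Omega G^{-1}V^\top}\le401d^3$.
\end{lemma}

\begin{proof}
Fix $j\in[k]$ and condition on all columns of $\Omega$ except the $j$-th. Choose a
unit vector $y\in\R^k$ orthogonal to the other $k-1$ columns of $G$. The distance
from the $j$-th column of $G$ to the span of the others is at least
$|\ip{Vy,\Omega_{*,j}}|$. The unit vector $Vy$ has a coordinate $i$ of absolute value
at least $d^{-1/2}$. Once the other entries of $\Omega_{*,j}$ are fixed, at most one
value of $\Omega_{i,j}$ makes $|\ip{Vy,\Omega_{*,j}}|<1/(2\sqrt d)$.

So with probability at least $1-k/J\ge99/100$, all $k$ distances are at least
$1/(2\sqrt d)$. Then $G$ is invertible, and the norms of the rows of $G^{-1}$ are
the reciprocals of these distances. Hence $\norm{G^{-1}}\le2\sqrt{dk}$. Since
$\norm{\Omega}\le200k\sqrt{dk}$, we get
$\norm{I-\Omega G^{-1}V^\top}\le1+400k^2d\le401d^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lra}]
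Assume the event of Lemma~\ref{lem:start}. Let $R=(A^\top A)^\ell$ and
$E=I-\Omega G^{-1}V^\top$. Then $RE=R-YG^{-1}V^\top$ and $V^\top E=0$. Since
$(I-\Pi)Y=0$,
\[
   (I-\Pi)R=(I-\Pi)RE=(I-\Pi)\,R(I-VV^\top)\,E .
\]
The $i$-th singular value of $R(I-VV^\top)$ is $\sigma_{k+i}(A)^{2\ell}$. Therefore
\begin{equation}\label{eq:power}
   \sigma_i\bigl((I-\Pi)R\bigr)\le401d^3\,\sigma_{k+i}(A)^{2\ell}.
\end{equation}

Let $\theta=\sigma_i(A(I-\Pi))$, and suppose that $\theta>0$. The top $i$ right
singular vectors of $A(I-\Pi)$ span an $i$-dimensional subspace of the range of
$I-\Pi$. Every unit vector $x$ in this subspace has $\norm{Ax}_2\ge\theta$. By
Jensen's inequality,
\[
   \norm{(I-\Pi)Rx}_2\ge x^\top Rx\ge(x^\top A^\top Ax)^\ell\ge\theta^{2\ell}.
\]
The Courant--Fischer theorem now gives $\sigma_i((I-\Pi)R)\ge\theta^{2\ell}$.
Together with~\eqref{eq:power},
\[
   \theta\le(401d^3)^{1/(2\ell)}\sigma_{k+i}(A)\le e^{\eps/2}\sigma_{k+i}(A)
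   \le(1+\eps)\,\sigma_{k+i}(A).
\]
Taking $\ell_p$ norms over $i$ gives~\eqref{eq:lra}.

The algorithm computes $T=(2\ell+1)k$ products. Each one lengthens the entries by
$O(\log(nd))$ bits, so we may take $B=O(\ell\log(nd))$. Then $TB=O(\tau^3)$, and
Theorem~\ref{thm:simulation} with $\delta/3$ in place of $\delta$ gives the running
time.
\end{proof}

\subsection{Linear Systems}

\begin{proof}[Proof of Theorem~\ref{thm:systems}]
Let $\ell=\lceil2\kappa^2\ln(1/\eps)\rceil$. For each of the $O(\log n)$ powers of
two $\rho$ with $1\le\rho\le2\norm{A}_F^2$, run $\ell$ steps of
\[
   x_0=0,\qquad x_{j+1}=x_j+\rho^{-1}A^\top(b-Ax_j).
\]
Output the final iterate with the smallest residual.

As $A$ is a nonzero integer matrix, $\norm{A}\ge1$, so one of the values $\rho$ lies
in $[\norm{A}^2,2\norm{A}^2)$. For this value, each step multiplies the residual
$b-Ax_j$ by $I-\rho^{-1}AA^\top$. That matrix is symmetric, with eigenvalues in
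$[0,1-1/(2\kappa^2)]$. Hence $\norm{b-Ax_\ell}_2\le\eps\norm{b}_2$.

For every $\rho$, the vectors $\rho^jx_j$ and $\rho^j(b-Ax_j)$ are integral, with
entries of $O(\ell\log n)$ bits. So the whole computation uses $T=O(\ell\log n)$
products with $B=O(\ell\log n)$, and $n\poly(\tau)$ further time. Since
$\ell\log n=O(\tau^2)$, we have $TB=O(\tau^4)$. Theorem~\ref{thm:simulation} with
$\delta/4$ in place of $\delta$ completes the proof.
\end{proof}

\begin{thebibliography}{HKNS15}
\small

\bibitem[ABM25]{ABM25} E.~Anand, J.~van den Brand and R.~McCarty.
The structural complexity of matrix-vector multiplication. arXiv:2502.21240, 2025.

\bibitem[ADKF70]{ADKF70} V.~Arlazarov, E.~Dinic, M.~Kronrod and I.~Farad\v{z}ev.
On economical construction of the transitive closure of a directed graph.
\emph{Soviet Math.\ Doklady}, 1970.

\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided
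graphs. arXiv:2610.06783, 2026.

\bibitem[BCW22]{BCW22} A.~Bakshi, K.~Clarkson and D.~Woodruff.
Low-rank approximation with $1/\epsilon^{1/3}$ matrix-vector products.
\emph{STOC}, 2022.

\bibitem[BHSW20]{BHSW20} M.~Braverman, E.~Hazan, M.~Simchowitz and B.~Woodworth.
The gradient complexity of linear regression. \emph{COLT}, 2020.

\bibitem[BN23]{BN23} A.~Bakshi and S.~Narayanan.
Krylov methods are (nearly) optimal for low-rank approximation.
arXiv:2304.03191, 2023.

\bibitem[CGL15]{CGL15} R.~Clifford, A.~Gr{\o}nlund and K.~G. Larsen.
New unconditional hardness results for dynamic and online problems.
\emph{FOCS}, 2015.

\bibitem[CKL18]{CKL18} D.~Chakraborty, L.~Kamma and K.~G. Larsen.
Tight cell probe bounds for succinct Boolean matrix-vector multiplication.
\emph{STOC}, 2018.

\bibitem[CKSU05]{CKSU05} H.~Cohn, R.~Kleinberg, B.~Szegedy and C.~Umans.
Group-theoretic algorithms for matrix multiplication. \emph{FOCS}, 2005.

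\bibitem[Cop82]{Cop82} D.~Coppersmith.
Rapid multiplication of rectangular matrices. \emph{SIAM J.\ Comput.}, 1982.

\bibitem[CW13]{CW13} K.~Clarkson and D.~Woodruff.
Low rank approximation and regression in input sparsity time. \emph{STOC}, 2013.

\bibitem[DDH07]{DDH07} J.~Demmel, I.~Dumitriu and O.~Holtz.
Fast linear algebra is stable. \emph{Numerische Mathematik}, 2007.

\bibitem[DEM26]{DEM26} M.~Derezi\'nski, E.~Epperly and R.~Meyer.
The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.

\bibitem[GHJ$^+$16]{GHJ16} D.~Garber, E.~Hazan, C.~Jin, S.~Kakade, C.~Musco,
P.~Netrapalli and A.~Sidford.
Faster eigenvector computation via shift-and-invert preconditioning.
\emph{ICML}, 2016.

\bibitem[HKNS15]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai and T.~Saranurak.
Unifying and strengthening hardness for dynamic problems via the online
matrix-vector multiplication conjecture. \emph{STOC}, 2015.

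\bibitem[HMT11]{HMT11} N.~Halko, P.-G. Martinsson and J.~Tropp.
Finding structure with randomness: probabilistic algorithms for constructing
approximate matrix decompositions. \emph{SIAM Review}, 2011.

\bibitem[HS52]{HS52} M.~Hestenes and E.~Stiefel.
Methods of conjugate gradients for solving linear systems.
\emph{J.\ Res.\ Nat.\ Bur.\ Standards}, 1952.

\bibitem[KW24]{KW24} P.~Kacham and D.~Woodruff.
Faster algorithms for Schatten-$p$ low rank approximation. arXiv:2407.11959, 2024.

\bibitem[LW17]{LW17} K.~G. Larsen and R.~Williams.
Faster online matrix-vector multiplication. \emph{SODA}, 2017.

\bibitem[MM15]{MM15} C.~Musco and C.~Musco.
Randomized block Krylov methods for stronger and faster approximate singular value
decomposition. \emph{NeurIPS}, 2015.

\bibitem[MN14]{MN14} M.~A. Maddah-Ali and U.~Niesen.
Fundamental limits of caching. \emph{IEEE Trans.\ Inform.\ Theory}, 2014.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson.
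Hardness vs randomness. \emph{J.\ Comput.\ System Sci.}, 1994.

\bibitem[PRS97]{PRS97} P.~Pudl\'ak, V.~R\"odl and J.~Sgall.
Boolean circuits, tensor ranks, and communication complexity.
\emph{SIAM J.\ Comput.}, 1997.

\bibitem[SAR18]{SAR18} M.~Simchowitz, A.~El Alaoui and B.~Recht.
Tight query complexity lower bounds for PCA via finite sample deformed Wigner law.
\emph{STOC}, 2018.

\bibitem[Wil07]{Wil07} R.~Williams.
Matrix-vector multiplication in sub-quadratic time (some preprocessing required).
\emph{SODA}, 2007.

\bibitem[Woo14]{Woo14} D.~Woodruff.
Sketching as a tool for numerical linear algebra.
\emph{Foundations and Trends in Theoretical Computer Science}, 2014.

\bibitem[YCTC17]{YCTC17} Q.~Yan, M.~Cheng, X.~Tang and Q.~Chen.
On the placement delivery array design for centralized coded caching scheme.
\emph{IEEE Trans.\ Inform.\ Theory}, 2017.

\bibitem[ZWZ$^+$26]{ZWZ26} H.~Zhang, W.~Wu, C.~Zhang, Y.~Li, C.~Zheng, C.~Fang,
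H.~Li and Z.~Lin.
Matrix-vector complexity of low-rank approximation. arXiv:2609.35840, 2026.

\end{thebibliography}

\end{document}
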